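# Critical configurations and tube of typical trajectories for the Potts and Ising models at fixed temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Metropolis dynamics of the ferromagnetic $q$-state Potts model, $q\ge2$, without external field on the $L\times L$ torus. The inverse temperature is large but fixed, and $L\to\infty$. With probability tending to one, a transition between pure phases runs through a strip that winds around the torus. The walls of the strip are asymptotically independent Brownian bridges, and the probability of completing the transition from a typical strip is its area fraction. We find the scaling limit of the trajectory: on a time scale of order $L^3$, the width of the strip is a three-dimensional Bessel process and its centre is an independent Brownian motion. The times between transitions are asymptotically independent exponential variables, on a scale of exact order $L^2e^{2\tau L}$, where $\tau$ is the surface tension.

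## 1. Introduction

A finite system at phase coexistence spends long periods in one pure phase and occasionally passes to another. Three questions are traditionally asked about this *tunneling*. The first is how long one waits for a transition. The second is which *critical configurations* must be crossed. The third is how the system moves during the transition, that is, what the *tube of typical trajectories* is.

For the two-dimensional Potts model without field, these questions have been answered on a fixed torus as the inverse temperature $\beta$ tends to infinity. Nardi and Zocca [20] treated the first, and Bet, Gallo and Nardi [2] the other two. In that limit a phase is a single configuration and only energy matters. At fixed temperature in a large volume, a phase contains a positive density of excitations, interfaces are rough, and typical configurations have energy far above the barrier between ground states.

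In this paper we answer the three questions for every $q\ge2$ and every fixed $\beta\ge\beta_0(q)$, as $L\to\infty$. Theorem 3.1 describes the critical configurations. Theorem 4.1, our main result, gives the scaling limit of the trajectory. Theorem 4.2 describes the sequence of transitions. It determines their time scale up to a factor $1+o(1)$ in terms of the surface tension, the stiffness and the mobility $m_L$ of a single interface. We prove that $m_L$ stays between two positive constants. We do not prove that it converges, and we do not treat temperatures close to the critical one.

The proof has three parts. First, we write an interface as a string of random walk steps and show that rearrangements of the steps can be carried out by spin flips at a controlled cost. Carrying one step around the torus translates the interface, and this bounds the mobility from below. Second, we show that the shape of an interface relaxes much faster than its position. The walls of a strip therefore move as independent Brownian motions. Third, we connect thin strips to the pure phase by bringing the walls almost into contact and erasing the strip from its narrowest point. No monotonicity is used.

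*Related work.* Kim and Seo obtained Eyring–Kramers formulas in fixed volume [12], and on growing square tori when $e^\beta\gg L^3$ [13]. At fixed temperature, the exponential rate of the spectral gap of the planar Ising model with free boundary was found in [19, 7]. Bounds of surface order for Potts models on tori are in [3]. For the Ising model in a vanishing field, see [21]. Brendel, Barkema and van Beijeren [4] described magnetization reversal on the torus by two diffusing interfaces and tested this description numerically. Our results prove it at low temperature. Green–Kubo formulas for the mobility go back to Spohn [22], and transition paths of finite-dimensional diffusions are studied in [6, 17].

Ganguly and Gheissari [9] recently proved polynomial mixing for the Ising model with plus boundary at all subcritical temperatures. Like them, we separate the interface from the small contours and use a weak Poincaré inequality. We need a relaxation time $o(L^3)$, which we obtain by a different argument. Our random walk representation is the standard one of Ornstein–Zernike theory [5, 10], and the corrector method is that of Kipnis and Varadhan [14].

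Section 2 defines the model, and Sections 3 and 4 state the results. Section 5 contains the equilibrium estimates. Sections 6 and 7 study the motion of an interface and of a strip. Section 8 proves the main results. Two lemmas are proved in the Appendix.

## 2. Model description

Let $\Lambda$ be the set of unit squares, called *sites*, that tile $(\mathbb R/L\mathbb Z)^2$. Their sides and corners are called *edges* and *vertices*. For $\sigma\in\mathcal X=\mathbb Z_q^\Lambda$, the energy $H(\sigma)$ is the number of edges separating different spins. The Gibbs measure is $\mu(\sigma)\propto e^{-\beta H(\sigma)}$.

A *flip* changes the spin at one site. The process $(X_t)$ performs each flip $\sigma\to\sigma'$ at rate $e^{-\beta[H(\sigma')-H(\sigma)]^+}$. Let $\mathcal L$ be its generator and put $\nabla f=f(\sigma')-f(\sigma)$. The Dirichlet form is
$$\mathcal E(f,g)=\sum_{\text{flips }\{\sigma,\sigma'\}}\big(\mu(\sigma)\wedge\mu(\sigma')\big)\nabla f\,\nabla g=-\mu(f\mathcal Lg).$$
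We call $\mu(\sigma)\wedge\mu(\sigma')$ the *conductance* of the flip and write $\mathcal E(f)=\mathcal E(f,f)$.

Throughout, $q\ge2$ and $\beta\ge\beta_0(q)$ are fixed, with $\beta_0(q)$ sufficiently large, and $L\to\infty$. Positive constants $c,C$ may depend on $q$ and $\beta$.

## 3. Gates and critical configurations

### 3.1 Definitions and notations

#### 3.1.1 Model-independent definitions

Let disjoint sets $\mathcal V_r$, $r\in\mathbb Z_q$, called *valleys*, be given, and put $\mu^r=\mu(\cdot\mid\mathcal V_r)$. Unless stated otherwise, the process starts from $\mu^0$.

Put $T_0=0$. Let $T_k$ be the first time after $T_{k-1}$ at which the process is in a valley different from the one occupied at time $T_{k-1}$. The *transition path* $\omega_k$ is the trajectory from the last exit from the old valley until $T_k$. It *runs in* a set if it stays in that set until its final jump. A *gate* is a set that $\omega_1$ meets with probability tending to one.

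#### 3.1.2 Model-dependent definitions

- The gradient $d\sigma$ labels each edge by the difference of the adjacent spins, upper minus lower or right minus left. A *flow* is a labelling of the edges that agrees with some gradient around each vertex. Its *length* $|\eta|$ is its number of nonzero labels. Flows can be added, and $|\eta+\eta'|\le|\eta|+|\eta'|$.

- A *contour* is a flow with connected support. Every flow is uniquely a sum of vertex-disjoint contours. A *bubble* is a contour of diameter at most $\log^2L$, and all other contours are *large*. A bubble $\kappa$ equals $du_\kappa$ for a unique $u_\kappa$ that vanishes in its exterior.

- Let $\sigma^*=\sigma-\sum_\kappa u_\kappa$ be $\sigma$ with its bubbles erased, and let $\rho_r$ be the fraction of spins $r$ in $\sigma^*$. The valleys are
$$\mathcal V_r=\{\rho_r\ge1-L^{-1/10}\}.$$
Each has measure $1/q-o(1)$, by Lemma 5.2. A flip changes $\sigma^*$ at $O(\log^4L)$ sites.

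- The *flux* of a flow is the sum of the labels of the horizontal edges in a column. It is the same in every column. An *interface* is a contour $\gamma$ of flux $1$ and length at most $1.1L$ that lies in a horizontal band of height $L^{2/3}$. Lifted to the cylinder, it is the gradient of a configuration $u_\gamma$ equal to $0$ below and $1$ above. If $\gamma$ lies above the line at height $k$, its *position* is
$$Y(\gamma)=L^{-2}\big(kL+\#\{v\text{ above that line}:u_\gamma(v)=0\}\big)\in\mathbb R/\mathbb Z.$$

- Let $\mathcal S^+$ consist of the $\sigma$ with $\rho_0,\rho_1\ge\frac12L^{-1/10}$ for which $\sigma^*$ has exactly two contours: an interface $\gamma_1$ with spin $0$ below it, and the mirror image $\gamma_2$ of an interface, with spin $0$ above it. Thus $\sigma^*$ is a horizontal strip of phase $1$ in phase $0$. Its width, wall positions and centre are
$$W=1-\rho_0,\qquad Y_1=Y(\gamma_1),\qquad Y_2=Y_1+W,\qquad M=Y_1+W/2.$$
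Note that $-Y_2$ is the position of the mirror image of $\gamma_2$.

- Put $\mathcal S=\mathcal S^+\setminus(\mathcal V_0\cup\mathcal V_1)$. The images of $\mathcal S$ under rotations and spin permutations are the *channels*. Any two valleys are joined by two channels, one horizontal and one vertical. We transport $W$ and $M$ to the other channels by symmetry.

### 3.2 Main results

**Theorem 3.1 (Gates and critical configurations).**

(a) *With probability tending to one, $\omega_1$ runs in a single channel. Hence, for every $w\in(0,1)$, the strips with $|W-w|\le1/L$ in the channels adjacent to $\mathcal V_0$ form a gate.*

(b) *In $\mu(\cdot\mid\mathcal S)$-probability,*
$$\mathbb P_\sigma(\text{the first valley reached is }\mathcal V_1)-W(\sigma)\longrightarrow0.$$

(c) *Condition $\omega_1$ to run in $\mathcal S$ and observe it at a uniformly chosen time. Let $\hat h_i(x)$ be the height of the lowest edge of $\gamma_i$ in column $\lfloor xL\rfloor$. Then the profiles $L^{-1/2}(\hat h_i(x)-\hat h_i(0))_{0\le x\le1}$, $i=1,2$, converge in law to independent Brownian bridges. Their variance parameter is the constant $\chi$ of Proposition 4.1.*

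## 4. Tube of typical paths

### 4.1 Definitions and notations

The time scales are determined by a system with one interface.

- For a set $A$ of vertices, let $Z(A)=\sum_\xi e^{-\beta|\xi|}$, where $\xi$ ranges over families of disjoint bubbles avoiding $A$. We identify a flow with its vertex set when convenient. If $\Gamma$ is a sum of disjoint large contours, its *weight* is $w(\Gamma)=e^{-\beta|\Gamma|}Z(\Gamma)/Z(\emptyset)$. Let $z_L$ be the total weight of all interfaces.

- Let $\mathcal Y$ be the set of flows made of one interface and any number of bubbles, with probability measure $\nu_1(\eta)\propto e^{-\beta|\eta|}$. The marginal of the interface is $\nu_1(\gamma)=w(\gamma)/z_L$. A flip at $v$ adds a multiple of $d\mathbf 1_v$. Put
$$\mathcal E_1(f)=L^3\sum_{\text{flips }\{\eta,\eta'\}\subset\mathcal Y}\big(\nu_1(\eta)\wedge\nu_1(\eta')\big)(\nabla f)^2,\qquad m_L=\min_G\mathcal E_1(Y+G).$$
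Here $G$ ranges over translation-invariant real functions, and $\nabla Y$ is the representative of smallest modulus. We call $m_L$ the *mobility*.

**Proposition 4.1.** *There are constants $\tau,\chi>0$, the surface tension and the inverse stiffness, such that*
$$z_L=(1+o(1))\sqrt{L/(2\pi\chi)}\;e^{-\tau L}.$$
*Moreover $c\le m_L\le C$.*

We define
$$t_L=\frac{L^3}{4m_L},\qquad\theta_L=\frac{t_L}{z_L^2}=(1+o(1))\frac{\pi\chi}{2m_L}L^2e^{2\tau L}.$$

### 4.2 Main results

Let $\mathsf R$ be a three-dimensional Bessel process started at $0$, and let $\zeta$ be its hitting time of $1$. Let $\mathsf B$ be a standard Brownian motion and let $\mathsf U$ be uniform on $\mathbb R/\mathbb Z$. Take $\mathsf R,\mathsf B,\mathsf U$ independent.

**Theorem 4.1 (Scaling limit of the tube).** *Condition $\omega_1$ to run in $\mathcal S$, and measure time from its beginning in units of $t_L$. Its duration and its stopped trajectory $(W,M)$ converge jointly in law, in the uniform topology, to*
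$$\zeta\qquad\text{and}\qquad\big(\mathsf R_{t\wedge\zeta},\ \mathsf U+\tfrac12\mathsf B_{t\wedge\zeta}\big)_{t\ge0}.$$

**Theorem 4.2 (Successive transitions).** *Any fixed number of successive transitions converge jointly in law. In the limit, given the earlier transitions, the following three objects are independent:*

(a) *the waiting time $(T_k-T_{k-1})/\theta_L$, which is exponential of rate $q-1$;*

(b) *the channel of $\omega_k$, which is uniform among the $2(q-1)$ channels adjacent to the current valley;*

(c) *the rescaled trajectory of $\omega_k$, which has the law given in Theorem 4.1.*

*In particular, for $s\ne0$, the hitting time of $\mathcal V_s$ divided by $\theta_L$ converges to an exponential variable of mean one.*

**Corollary 4.1 (Ising model).** *For $q=2$, the reversals of the magnetization converge on the scale $\theta_L$ to a Poisson process of rate one. During a reversal from minus to plus, the mean magnetization of $X_t^*$ converges on the scale $t_L$ to $2\mathsf R_{t\wedge\zeta}-1$.*

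## 5. Free-energy landscape between two phases

The letter $b$ denotes constants that depend only on $q$. Put $R=\lceil1000\beta^{-1}\log L\rceil$. We write $L^\delta$ for any factor bounded by $C(\log L)^Ce^{bR}$. Only finitely many such factors occur, and we take $\beta_0$ so large that all of them are eventually below $L^{1/100}$. *Negligible* means $O(L^{-20})$.

### 5.1 Bubbles

Let $\pi_A$ be the law of the bubble gas with partition function $Z(A)$. At most $b^k$ contours of length $k$ contain a given vertex, so the Peierls argument gives
$$\pi_A(\kappa\in\xi)\le e^{-\beta|\kappa|},\qquad Z(A\cup A')\ge e^{-|A'|}Z(A).\tag{5.1}$$
In particular, the expected number of bubbles longer than $R$ is $O(L^{-100})$.

The cluster expansion [15] gives
$$\log Z(A)=\sum_{\mathsf c\cap A=\emptyset}\phi(\mathsf c),\qquad|\phi(\mathsf c)|\le e^{-\beta|\mathsf c|/2}.$$
The *clusters* $\mathsf c$ are the connected unions of supports of bubbles. The coefficients $\phi(\mathsf c)$ respect the lattice symmetries, and they do not depend on $L$ when $|\mathsf c|\le\log^2L$. Consequently
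$$\Big|\log\frac{Z(A\cup A')Z(\emptyset)}{Z(A)Z(A')}\Big|\le\sum_{x\in A}e^{-\operatorname{dist}(x,A')}.\tag{5.2}$$

### 5.2 Interfaces

Let $\gamma$ have flux $1$ and length at most $1.1L$. It has at most $0.1L$ vertical edges, so it lifts to the cylinder. Let $t(\mathsf c)$ be the number of its edges touching $\mathsf c$, and put
$$\psi(\mathsf c)=t(\mathsf c)e^{-\beta|\mathsf c|/2}-\phi(\mathsf c)\mathbf 1_{t(\mathsf c)>0}\ge0.$$
Let $\beta'=\beta+\sum e^{-\beta|\mathsf c|/2}$, the sum being over planar clusters that touch a fixed edge. Then
$$w(\gamma)=(1+O(L^{-100}))\,e^{-\beta'|\gamma|}\sum_{\mathcal C}\prod_{\mathsf c\in\mathcal C}(e^{\psi(\mathsf c)}-1),\tag{5.3}$$
where $\mathcal C$ ranges over sets of clusters of size at most $\log^2L$ touching $\gamma$. Each factor in the product lies in $[0,e^{-\beta|\mathsf c|/3}]$.

The pair $\mathbf a=(\gamma,\mathcal C)$ is an *animal*. A *cut column* contains exactly one horizontal edge of $\gamma$, the *cut edge*, and no horizontal edge of a cluster in $\mathcal C$. Cutting at the midpoints of the cut edges divides the animal into *pieces*. Its weight in (5.3) is the product of the weights of its pieces, and pieces can be concatenated freely.

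A piece $P$ has a *displacement* $(\ell,j)$, made of its width and its height. Its *size* $|P|$ counts its contour edges and cluster edges. Each of its $\ell-1$ interior columns contains at least two edges, so $|P|-\ell\ge(|P|-1)/2$. There are at most $b^k$ pieces of size $k$. Let $I_j$ be the piece of width one that consists of a vertical step of height $j$.

Let $p(P)$ be the weight of the planar piece $P$ multiplied by $e^{\tau\ell}$. For $\tau\le\beta'$,
$$p(P)\le e^{-\beta(|P|-1)/6}\wedge e^{-\beta'|j|},\qquad p(I_j)=e^{\tau-\beta'}e^{-\beta'|j|}.\tag{5.4}$$
Hence a unique $\tau\le\beta'$ makes $p$ a probability, and then $|\tau-\beta|\le1$ and $p(I_0)\ge0.9$. Put $\bar\ell=\mathbb E_p\ell$ and $\chi=\mathbb E_pj^2/\bar\ell$.

Let $\nu$ be the probability proportional to $\prod p(P_i)$ on closed strings of pieces with total displacement $(L,0)$, placed on the cylinder modulo vertical shifts by $L$. We also call these strings animals. Choose a *root* $o$ uniformly among the $n$ cut edges. Then $o$ is uniform on the torus. Independently of $o$, the sequence $(P_1,\dots,P_n)$ has law proportional to $n^{-1}\prod p(P_i)$.

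Let $N_P$ be the number of pieces equal to $P$, and let $b_1=b_1(q)$ be the constant of Lemma 6.2. An animal is *regular* if:

- (R1) for every $j$, any $j$ consecutive pieces have total size at most $2j+R$;
- (R2) its total size is at most $1.05L$ and its vertical extent is at most $L^{0.6}$;
- (R3) $\sum_ie^{2b_1|P_i|}\le CL$;
- (R4) $|N_P-p(P)L/\bar\ell|\le\log^2L\,\sqrt{1+Lp(P)}$ whenever $|P|\le R+2$.

It is *proper* if its contour is an interface and its pieces have size at most $\log^2L$. Regular animals are proper.

**Lemma 5.1.** *The formula for $z_L$ in Proposition 4.1 holds. Moreover:*

(a) *an animal is regular with $\nu$-probability $1-O(L^{-40})$, and the law of its contour is within $O(L^{-40})$ of $\nu_1$;*

(b) *the proper animals with contour $\gamma$ have $\nu$-mass at most $2\nu_1(\gamma)$;*

(c) *the contours of flux $1$ and length at most $1.1L$ that are not interfaces have total weight $O(L^{-40})z_L$.*

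*Proof.* Let $S_n$ be the random walk whose steps are the displacements of independent pieces. It is aperiodic, symmetric in its second coordinate, and has exponential moments. By the local limit theorem, the closed strings have total weight
$$L^2e^{-\tau L}\sum_n\frac1n\,\mathbb P\big(S_n=(L,0)\big)=(1+o(1))\frac{Le^{-\tau L}}{\sqrt{2\pi\chi L}}.$$
Animals without a cut column have size at least $2L$. Their total weight is at most $b^Le^{-4\beta L/3}$, which is exponentially smaller.

The law of the rooted sequence is thus at most $CL^{3/2}$ times the law of independent pieces. For independent pieces, $\mathbb E_pe^{\beta(|P|-1)/12}\le2$. Exponential Chebyshev bounds then give (R1), (R2) and (R4), and Rosenthal's inequality of order $100$ gives (R3), outside an event of probability $O(L^{-50})$. Strings that pass the root are covered by cyclic invariance. All the assertions now follow from (5.3). ∎

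### 5.3 Strips

We use the normalization
$$\mu_2=q\mu/z_L^2,\qquad\mathcal E_2=qL^3\mathcal E/z_L^2=4qm_L\theta_L\,\mathcal E.$$

**Lemma 5.2.**

(a) *Uniformly over configurations $u$ without bubbles, $\mu(\sigma^*=u)=(1+o(1))w(du)/q$. On $\mathcal S^+$, a pair of walls has $\mu_2$-mass $(1+o(1))\nu_1(\gamma_1)\nu_1(\gamma_2)$.*

(b) *The configurations of $\mathcal Y$ from which a flip can leave $\mathcal Y$ have $\nu_1$-mass $O(L^{-40})$. The configurations of $\mathcal S$ from which a flip can leave $\mathcal S^+$ have $\mu_2$-mass $O(L^{-40})$.*

(c) *The configurations with $\max_r\rho_r\le0.7$ that lie in no channel have $\mu_2$-mass $O(L^{-40})$.*

*Proof.* (a) A sum $\Gamma$ of large contours with total length $k$ has at most $k/\log^2L$ components, so there are at most $b^k$ such sums. Since $w(\Gamma)\le e^{-\beta k}$, the partition function is $(q+o(1))Z(\emptyset)$. The second assertion follows from (5.2).

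(b) Suppose that the walls come from regular animals and that all bubbles have length at most $R$. A flip alters only the contours touching its site. If it touches a wall, the alteration lies between two cut columns and involves $O(R)$ edges. The rest of the wall stays connected, and all other new contours have length $O(R)$. The result therefore lies in $\mathcal Y$ or $\mathcal S^+$, respectively.

(c) By the count in (a) and the bound $\tau\le\beta+1$, we may assume $H(\sigma^*)\le2.1L$. Every nonconstant row or column of $\sigma^*$ contributes at least two edges. If there were both a constant row and a constant column, all constant lines would carry the same spin. The other spins would then occupy at most $(1.05L/2)^2<0.3L^2$ sites, which is excluded.

So, after a rotation, no column is constant. Then at most $0.05L$ rows are nonconstant, and some column contains exactly two edges. The constant rows therefore carry two spins, say $0$ and $1$, lying in two disjoint arcs. Each of these spins fills at least $L/4$ rows. Each gap between the arcs contains a contour of nonzero flux, whose length is at least $L$. There is no room for a third such contour, so these two have fluxes $\pm1$ and lengths at most $1.1L$. Further large contours $\Gamma'$ multiply the weight by at most $e^{-\beta|\Gamma'|}$, and the sum of these factors is $O(L^{-100})$. Conclude by (5.2) and Lemma 5.1(c). ∎

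## 6. Motion of a single interface

### 6.1 From spin flips to moves of pieces

We repeatedly use the following *sweeping rule*: giving a site the spin already held by two of its neighbours does not increase the energy.

This subsection applies both to flows and to spin configurations. Write a configuration as $\Gamma+\xi$, where $\xi$ is the family of bubbles and $\Gamma$ is the large part (for spins, $\Gamma$ is $\sigma^*$). Put $\bar f(\Gamma)=\pi_\Gamma f(\Gamma+\cdot)$ and
$$\mathcal F_v(f)=Z(\emptyset)^{-1}\sum_{\text{flips at }v}e^{-\beta\max(|\eta|,|\eta'|)}(\nabla f)^2.$$
Let $\mathcal F_v^\Gamma$ be the part of this sum in which both configurations have large part $\Gamma$.

**Lemma 6.1.** *Fix $\Gamma$ and regard $f$ as a function of $\xi$. For every set $A$ of vertices,*
$$w(\Gamma)\,|\pi_\Gamma f-\pi_{\Gamma\cup A}f|^2\le Ce^{3|A|}\sum_ve^{-\operatorname{dist}(v,A)}\mathcal F_v^\Gamma(f).\tag{6.1}$$
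*If $|f|\le1$, then*
$$w(\Gamma)\operatorname{Var}_{\pi_\Gamma}f\le L^\delta\sum_v\mathcal F_v^\Gamma(f)+CL^{-100}w(\Gamma).\tag{6.2}$$

*Proof.* For $D\supset\Gamma$ put $d_\kappa(D)=\pi_D[\mathbf 1_{\kappa\in\xi}(f(\xi)-f(\xi-\kappa))^2]$. Erase $u_\kappa$ column by column from the left, each column from the bottom. By the sweeping rule and the subadditivity of length, the energy never exceeds its initial value. The large part does not change. Given $\kappa$, each flip of this path determines the initial configuration. Thus
$$w(\Gamma)d_\kappa(\Gamma)\le|\kappa|^2\sum_{v:u_\kappa(v)\ne0}\mathcal F_v^\Gamma(f).\tag{6.3}$$

We claim that for every vertex $x$,
$$|\pi_Df-\pi_{D\cup x}f|\le B(D,x):=\sum_\kappa e^{-\beta|\kappa|/4-\operatorname{dist}(x,\kappa)}\sqrt{d_\kappa(D)}.$$
We use downward induction on $D$. Let $x\notin D$ and $p_\kappa=\pi_D(\kappa\in\xi)$. Conditioning on the bubble at $x$ gives
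$$\pi_Df-\pi_{D\cup x}f=\sum_{\kappa\ni x}p_\kappa\,\pi_{D\cup\kappa}\big[f(\cdot+\kappa)-f\big]+\sum_{\kappa\ni x}p_\kappa\big(\pi_{D\cup\kappa}f-\pi_{D\cup x}f\big).$$
The first sum is bounded by $\sum_{\kappa\ni x}\sqrt{p_\kappa d_\kappa(D)}\le B(D,x)/2$. In the second sum, add the vertices of $\kappa$ one at a time. By induction and (5.1), each of the at most $|\kappa|$ increments is bounded by $e^{2|\kappa|}B(D,x)$. Since $\sum_{\kappa\ni x}|\kappa|e^{(2-\beta)|\kappa|}\le1/2$, the claim follows. Now add the vertices of $A$ one at a time. Cauchy–Schwarz and (6.3) give (6.1).

For (6.2), consider the chain of [8] in which each admissible bubble is born at rate $e^{-\beta|\kappa|}$ and each bubble dies at rate one. Its Dirichlet form is $\sum_\kappa d_\kappa(\Gamma)$. Measure distance by the total length of the bubbles in the symmetric difference. For two states that differ by $\kappa$, the basic coupling changes the distance at mean rate at most
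$$-|\kappa|+\sum_{\kappa'\cap\kappa\ne\emptyset}|\kappa'|e^{-\beta|\kappa'|}\le-|\kappa|/2.$$
A contraction rate bounds the spectral gap from below [16, Theorem 13.1], so $\operatorname{Var}f\le2\sum_\kappa d_\kappa(\Gamma)$. Use (6.3) for $|\kappa|\le R$ and (5.1) for the remaining bubbles. ∎

A *move* replaces a string of consecutive pieces of an animal by another string with the same displacement. We require the total size $k$ of the two strings to be at most $10R$. Put
$$\mathcal D(F)=\sum_{\text{moves }\{\mathbf a,\mathbf a'\}}e^{-b_1k}\big(\nu(\mathbf a)\wedge\nu(\mathbf a')\big)|F(\mathbf a')-F(\mathbf a)|^2.$$
Given a second wall $\gamma_2$, let $\mathcal D^{\gamma_2}$ retain only moves between proper animals whose contours $\gamma$ avoid $\gamma_2$ and satisfy
$$w(\gamma+\gamma_2)\ge\tfrac12w(\gamma)w(\gamma_2).\tag{6.4}$$

**Lemma 6.2.** *For a suitable $b_1=b_1(q)$, the following hold.*

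(a) *If $|f|\le1$ on $\mathcal Y$, then $\mathcal D(\bar f)\le CL^{-3}\mathcal E_1(f)+O(L^{-20})$. Here $\bar f=0$ on improper animals.*

(b) *For $g$ on $\mathcal X$, $\ \sum_{\gamma_2}\nu_1(\gamma_2)\,\mathcal D^{\gamma_2}\big(\bar g(\cdot+\gamma_2)\big)\le CL^{-3}\mathcal E_2(g)$.*

*Proof.* Fix the two strings and their location. Let $A$ be the set of their contour vertices and $h$ the height of their left cut edge. Starting from either string, treat the columns between the two end columns from left to right. In each column, give spin $0$ to the sites below $h$, going upwards. Then give spin $1$ to the sites above $h$, going downwards. The sweeping rule applies at every step, and both strings lead to the same configuration.

So if $\Gamma$ and $\Gamma'$ differ by this replacement, they are joined by at most $bk^2$ flips within distance $bk$ of $A$. Along the way the length is at most $\max(|\Gamma|,|\Gamma'|)$. Add to this path a fixed family $\xi$ with law $\pi_{\Gamma\cup A}=\pi_{\Gamma'\cup A}$. By subadditivity and (5.1), each flip has coefficient at least
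$$e^{-|A|}\big(w(\Gamma)\wedge w(\Gamma')\big)\pi_{\Gamma\cup A}(\xi)$$
in $\mathcal F_v$. The flip and its index along the path determine $(\Gamma,\xi)$. Using (6.1) at the two ends, we get
$$\sum_{(\Gamma,\Gamma')}\big(w(\Gamma)\wedge w(\Gamma')\big)|\bar f(\Gamma)-\bar f(\Gamma')|^2\le Ce^{bk}\sum_ve^{-\operatorname{dist}(v,A)}\mathcal F_v(f).$$
Multiply by $e^{-b_1k}$, and sum over locations and over the at most $b^k$ pairs of strings of size $k$. For $b_1$ large, the result is at most $C\sum_v\mathcal F_v(f)$.

Lemmas 5.1(b) and 5.2(a) now give (b). For (a), extend $f$ by zero to all flows. The flips leaving $\mathcal Y$ and the moves involving improper animals contribute negligibly, by Lemmas 5.2(b) and 5.1(a). ∎

### 6.2 Translation and relaxation

Let $\Theta$ be the upward translation by one unit.

**Lemma 6.3.** *For every set $\mathcal A$ of regular animals,*
$$\sum_{\mathbf a\in\mathcal A}\nu(\mathbf a)|F(\Theta\mathbf a)-F(\mathbf a)|^2\le CL\,\mathcal D(F).$$
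*Only proper animals lying within distance $3$ of a member of $\mathcal A$ are needed on the right.*

*Proof.* By (R4) there are at least $cL$ pieces $I_1$. Choose one uniformly and exchange it with its left neighbour $n-1$ times. This translates the animal by $(1,1)$. Then carry a uniformly chosen $I_0$ once around to the right, which translates the animal by $(-1,0)$.

Exchanges preserve $\nu$. By (R3) and Cauchy–Schwarz, $|F(\Theta\mathbf a)-F(\mathbf a)|^2\le CL\sum e^{-b_1k}|\nabla F|^2$, with the sum taken along the path. A given move is used by $O(L)$ choices of a starting animal and a carried piece. Each choice has mass at most $\nu(\mathbf a)/(cL)$. ∎

**Lemma 6.4.** *Uniformly over $|F|\le1$,*
$$\mathbb E_\nu\operatorname{Var}(F\mid o)\le L^{2+\delta}\mathcal D(F)+o(1).$$

This is proved in Appendix A.1. Together with (6.2) and Lemma 6.2(a), it shows that any $|f|\le1$ on $\mathcal Y$ is within squared $L^2$-distance $L^{-1+\delta}\mathcal E_1(f)+o(1)$ of a function of the root bounded by one. The same bound, up to a constant, holds for the fourth power of the $L^4$-distance. A translation-invariant function $h$ has constant conditional mean given the root. Hölder's inequality therefore gives
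$$|\operatorname{Cov}_{\nu_1}(f,h)|\le o(1)\big(1+\mathcal E_1(f)\big)\|h\|_{4/3}.\tag{6.5}$$

### 6.3 The corrector

To pass between one interface and two, we must remove the dependence on distant bubbles. Let $|f|\le1$ in one of two settings.

- In the first, $f$ is defined on $\mathcal Y$ and $\mathcal E_*=\mathcal E_1$.
- In the second, we work on $\mathcal S^+$ with $\gamma_2$ frozen and $\gamma=\gamma_1$, and $f$ vanishes outside $\mathcal S$. The measure is $\mu_2/\nu_1(\gamma_2)$, and $\mathcal E_*$ is the corresponding part of $\mathcal E_2/\nu_1(\gamma_2)$.

Let $n=\lfloor L^{0.7}\rfloor$ or $n=\lfloor L^{0.8}\rfloor$, and put $k=\lfloor LY(\gamma)\rfloor$. Consider the $n^2$ bands $B=B_{ij}$ between the heights $k-i$ and $k+j$, for $n<i,j\le2n$. Let $\xi_B$ be the family of bubbles meeting $B$, and define
$$f_B=\mathbb E[f\mid\gamma,\xi_B],\qquad\Pi f=n^{-2}\sum_Bf_B.$$
By (5.2), the marginals of $(\gamma,\xi_B)$ in the two settings agree up to a uniform factor $1+o(1)$. In both settings we regard $\Pi f$ as a function on $\mathcal Y$, extended by zero where necessary. Put $D=\lceil3\log^2L\rceil$, and let $B^\circ$ be the set of sites of $B$ farther than $D$ from its boundary.

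**Lemma 6.5.** *For a flip at $v$ in $\mathcal Y$,*
$$\nabla\Pi f=n^{-2}\sum_B\mathbf 1_{v\in B^\circ}\,\mathbb E[\nabla f\mid\gamma,\xi_B]+e,$$
*where $e$ has squared norm $o(1)(1+\mathcal E_*(f))$ in the norm that defines $\mathcal E_1$.*

*Proof.* Let $V=\mathbb E\operatorname{Var}(f\mid\gamma)$. By (6.2), $L^3V\le L^\delta\mathcal E_*(f)+o(1)$.

First fix $B$. A flip in $B^\circ$ has a rate determined by $(\gamma,\xi_B)$, and it leaves the conditional law of the other bubbles unchanged. Hence $\nabla f_B=\mathbb E[\nabla f\mid\gamma,\xi_B]$ for such a flip. A flip farther than $D$ outside $B$ does not change $f_B$.

If the flip is within $D$ of the top of $B_{ij}$, then $\nabla f_{B_{ij}}=\nabla(f_{B_{ij}}-f_{B_{i,j-3D}})$. Orthogonality of martingale increments gives
$$\sum_j\|f_{B_{ij}}-f_{B_{i,j-3D}}\|_2^2\le3DV.$$
Each flip concerns $O(D)$ values of $j$, and each $j$ concerns $O(LD)$ flips. These terms thus have squared norm at most $CD^3Ln^{-2}\cdot L^3V$. The bottom of the band is treated in the same way.

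Finally, the $O(L)$ flips that touch $\gamma$ may change $k$ by one. This replaces $O(n)$ bands by as many others. Since $\|f_B-\bar f\|_2^2\le V$, the resulting squared norm is at most $CLn^{-2}\cdot L^3V$. The lemma follows because $L^{1+\delta}n^{-2}\to0$. ∎

Let $Q(f,g)(\eta)$ be $L^3/2$ times the sum of $\nabla f\,\nabla g$ over the flips from $\eta$, weighted by their rates. Then $\mathcal E_1(f,g)=\nu_1(Q(f,g))$.

A flip at $v$ changes $Y$ only if $v$ touches the interface. In that case $L^2|\nabla Y|\le1+a_v(\eta)+a_v(\eta')$, where $a_v$ is the total area enclosed by the bubbles touching $v$. By (5.1), $a_v$ has bounded moments given $\gamma$, and reversibility handles $a_v(\eta')$. Only $O(L)$ sites touch $\gamma$, so Cauchy–Schwarz gives
$$\|Q(Y,Y)\|_2\le C.\tag{6.6}$$
The same argument applies to $Y_1$ and $Y_2$ on $\mathcal S^+$.

**Proposition 6.1.** *We have $c\le m_L\le C$. There is a translation-invariant function $G$ with $\|G\|_\infty=o(1)$ that depends only on $\gamma$ and the bubbles within distance $3L^{0.7}$ of it, and such that $U=Y+G$ satisfies*
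$$\mathcal E_1(U)=m_L+o(1),\qquad\mathcal E_1(U,Y)=m_L+o(1),\qquad|\mathcal E_1(U,f)|\le o(1)\sqrt{\mathcal E_1(f)}\tag{6.7}$$
*uniformly over real functions $f$ on $\mathcal Y$.*

*Proof.* By (6.6), $m_L\le C$. Let $G_0$ be a minimizer with median zero, so that $\mathcal E_1(G_0)\le C$. Apply (6.5) with $f=h$ equal to the truncation of $G_0$ to $[-1,1]$. This shows that $G_0\to0$ in probability.

Let $G_1$ be the truncation of $G_0$ to $[-\varepsilon_L,\varepsilon_L]$, where $\varepsilon_L\to0$ slowly. On each flip, $\nabla(Y+G_1)$ is a convex combination of $\nabla(Y+G_0)$ and $\nabla Y$. Hence
$$\mathcal E_1(Y+G_1)\le m_L+2\nu_1\big(Q(Y,Y);|G_0|>\varepsilon_L\big)=m_L+o(1).$$
Put $G=\Pi G_1$ with $n=\lfloor L^{0.7}\rfloor$. The flips that change $Y$ lie in every $B^\circ$. So Lemma 6.5 and Jensen's inequality give $\mathcal E_1(U)=m_L+o(1)$.

By minimality, $Y+G_0$ is $\mathcal E_1$-orthogonal to all invariant functions. Averaging over translations shows that it is orthogonal to all real functions. Thus $\mathcal E_1(G-G_0)=\mathcal E_1(U)-m_L=o(1)$, which gives (6.7).

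Finally, let $f=e^{2\pi iU}$. Then $|\bar f|\ge1/2$ and $\bar f\circ\Theta=e^{2\pi i/L}\bar f$. Lemmas 6.3 and 6.2(a) give
$$cL^{-2}\le CL\big(L^{-3}\mathcal E_1(U)+L^{-20}\big),$$
so $m_L\ge c$. ∎

This completes the proof of Proposition 4.1.

## 7. Motion of a strip

### 7.1 The interior of a channel

On $\mathcal S^+$, define $U_1=Y_1+G$ using the first wall. Define $U_2=Y_2-G$ using the mirror image of the second wall and its nearby bubbles. Write $\mathbf Y=(Y_1,Y_2)$, considered modulo $(1,1)$.

**Proposition 7.1.** *Let $F$ be smooth on $\mathbb R^2/\mathbb Z(1,1)$. Let $f$ be bounded and equal to $F(U_1,U_2)$ on $\mathcal S^+$. Uniformly over $|g|\le1$ vanishing outside $\mathcal S$,*
$$\mathcal E_2(f,g)=-m_L\,\mu_2\big(g\,\Delta F(\mathbf Y)\big)+o(1)\big(1+\mathcal E_2(g)\big).$$

*Proof.* By Lemma 5.2(b), we may keep only the flips within $\mathcal S^+$. By locality, the $U_i$ have bounded energy there. Moreover $\nabla f=\sum_i(\partial_iF(\mathbf Y)+o(1))\nabla U_i$, and $\nabla U_i\,\nabla Y_j=0$ for $i\ne j$. Up to the stated error, the discrete product rule gives
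$$\mathcal E_2(f,g)=\sum_i\mathcal E_2\big(U_i,\,g\,\partial_iF(\mathbf Y)\big)-\sum_i\mu_2\big(g\,\partial_i^2F(\mathbf Y)\,Q(U_i,Y_i)\big).$$
By symmetry, take $i=1$. Let $\varphi$ be $g\,\partial_1F(\mathbf Y)$ or $g\,\partial_1^2F(\mathbf Y)$. By (6.6), $\mathcal E_2(\varphi)\le C(1+\mathcal E_2(g))$. Freeze $\gamma_2$ and use $\Pi$ with $n=\lfloor L^{0.8}\rfloor$. Lemma 6.5 gives $\mathcal E_1(\Pi\varphi)\le C(1+\mathcal E_*(\varphi))$.

The increments $\nabla U_1$ are determined by $(\gamma_1,\xi_B)$ and vanish outside $B^\circ$. Up to an error $o(1)(1+\mathcal E_*(\varphi))$, the first term therefore equals $\mathcal E_1(U,\Pi\varphi)$. By (6.7), this is itself such an error.

Up to the same error, the second term equals $\nu_1(\Pi\varphi\cdot Q(U,Y))$. The function $Q(U,Y)$ is translation invariant. It is bounded in $L^{4/3}$ by (6.6), since $Q(U,Y)^2\le Q(U,U)Q(Y,Y)$. By (6.5) and (6.7), we may replace it by $m_L$. It remains to sum over $\gamma_2$ with the weights $\nu_1(\gamma_2)$. ∎

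Let $\mathsf P_y$ be the law of the Brownian motion with generator $\Delta/4$, started at $y$ and stopped when $y_2-y_1$ reaches $\{0,1\}$. Before stopping, its width and centre are independent Brownian motions with variances $t$ and $t/4$.

**Proposition 7.2.** *Start at $\sigma\in\mathcal S$, measure time in units of $t_L$, and stop at the exit time $T$ from $\mathcal S$. For every bounded continuous function $\Phi$ of the stopped path $\mathbf Y$ and of $T$,*
$$\mathbb E_\sigma\Phi-\mathsf E_{\mathbf Y(\sigma)}\Phi\longrightarrow0\quad\text{in }\mu(\cdot\mid\mathcal S)\text{-probability}.$$

*Proof.* It suffices to show that the difference has mean tending to zero under every sequence of initial laws with uniformly bounded densities.

By Lemma 5.2(b), on bounded time intervals the stopped process agrees with high probability with the chain restricted to $\mathcal S^+$. For the stationary restricted chain, an increment of $Y_i$ is half the difference of a forward and a backward martingale increment [18]. The jumps of these martingales tend to zero, and their bracket rates are bounded in $L^2$ by (6.6). So the laws are tight, and all limits are continuous.

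Let $0\le s<s'<t$, and let $\Psi$ be bounded and measurable at time $s$. For $u>s$, let $g_u$ be the $\mu_2$-density of $\mathbb E[\Psi;\,T>u,\,X_u\in\cdot\,]$. It is bounded and vanishes outside $\mathcal S$. The spectral theorem for the killed semigroup gives $\mathcal E_2(g_u)\le C/(u-s)$. By Dynkin's formula and Proposition 7.1,
$$\mathbb E\big[\Psi\,(f(X_{t\wedge T})-f(X_{s'\wedge T}))\big]=-\frac1{4m_L}\int_{s'}^t\mathcal E_2(f,g_u)\,du=\mathbb E\Big[\Psi\int_{s'\wedge T}^{t\wedge T}\tfrac14\Delta F(\mathbf Y_u)\,du\Big]+o(1).$$
Since $f=F(\mathbf Y)+o(1)$, every limit is a Brownian motion with generator $\Delta/4$, stopped at a stopping time $T\le\infty$. Its width stays in $[0,1]$, and it belongs to $\{0,1\}$ at time $T$ if $T<\infty$. Hence $T$ is the exit time of the width from $(0,1)$. ∎

### 7.2 The ends of a channel

Consider two independent animals of law $\nu$, the second one reflected. Let $h_i(x)$ be the height of the first cut edge of the $i$-th animal in or after column $x$. Put
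$$\mathsf d=h_2-h_1,\qquad K_j=\{x:\mathsf d(x)\le\min\mathsf d+j\log^3L\}.$$
Call the pair *good* if both animals are regular, $|K_3|\le\log^{12}L$, and every piece meeting $K_2$ has size at most $(\log\log L)^2$. Vertical translations of either animal preserve goodness.

**Lemma 7.1.** *The pair is good with probability $1-o(1)$.*

This is proved in Appendix A.2.

**Proposition 7.3.** *Let $|g|\le1$ and $\mathcal E_2(g)\le C$. For fixed $\varepsilon\in(0,1/4)$,*
$$|\mu(g\mid\mathcal S,W\le\varepsilon)-\mu^0(g)|\le C\sqrt\varepsilon+o(1).$$

*Proof.* By Lemmas 5.1, 5.2 and 7.1, we may start from good pairs of animals with a density at most $C/\varepsilon$ with respect to $\nu\otimes\nu$.

**Step 1: bringing the walls together.** Put $s=\lceil\sqrt{\log L}\rceil$. Translate the first animal upwards, by the paths of Lemma 6.3, until $\min\mathsf d=s$. This takes at most $2\varepsilon L$ translations.

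We check (6.4) along the way. By (R1), a vertex of the moving wall in a column outside $K_1$ is at distance at least $c\log^3L$ from $\gamma_2$. There are at most $(\log L)^C$ other vertices. All columns within distance $\log L$ of them belong to $K_2$, where the pieces are small. So these vertices are at distance at least $cs/(\log\log L)^2$ from $\gamma_2$. The right side of (5.2) is therefore $o(1)$, and (6.4) holds.

Before each translation, the law of the pairs that are still moving has density at most $C/\varepsilon$. By Cauchy–Schwarz and Lemmas 6.3 and 6.2(b), the total change of $\bar g$ has mean square at most
$$(2\varepsilon L)^2\cdot\frac C\varepsilon\cdot CL\cdot L^{-3}\mathcal E_2(g)\le C\varepsilon.$$
The final pair has density at most $CL$. After adding bubbles with their conditional law, we obtain a configuration $\sigma$ whose law is at most $CL\mu_2$.

**Step 2: erasing the strip.** Put $u=\sigma^*$ and choose $x_0$ with $\mathsf d(x_0)=s$. Erase $u$ in the columns $x_0,x_0+1,\dots$, each from the bottom of the strip, keeping the summand $\sigma-u$ fixed.

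The first column has at most $2s$ nonzero sites, and erasing it increases the length of $du$ by at most $4s$. In each later column the sweeping rule applies. Moreover, the last site erased in such a column has three zero neighbours, so erasing it reduces the length by at least two. By subadditivity, the energy while column $x_0+j$ is being erased is at most
$$H(\sigma)+4s-2(j-1).$$

By (R1), this column requires at most $b(j+R)$ flips. Given $j$ and one of these flips, there are at most $e^{b(j+R)}$ possibilities for the erased part of $u$, again by (R1). The erased part and the flip determine $\sigma$. Cauchy–Schwarz with weight $e^j$ on column $x_0+j$ gives
$$\mathbb E\,|g(\sigma)-g(\sigma-u)|^2\le CRL\,e^{4\beta s}\sum_{j\ge0}e^{j+b(j+R)-2\beta(j-1)}\,L^{-3}\mathcal E_2(g)=o(1).$$

**Step 3: restoring the bubbles.** The configuration $\sigma-u$ has no large contour, and its bubbles have law $\pi_A$ with $A=\gamma_1\cup\gamma_2$. Since $|A|\le2.2L$ and $\tau\ge\beta-1$, (6.1) gives
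$$|\pi_Ag-\pi_\emptyset g|^2\le Ce^{7L}z_L^2=o(1).$$
Finally, $\pi_\emptyset g=\mu^0(g)+o(1)$ by Lemma 5.2(a). ∎

## 8. Proofs of the main results

Fix a smooth function $F_0$ equal to $1$ on $(-\infty,0.4]$ and to $0$ on $[0.6,\infty)$. Put $f_0=F_0(U_2-U_1)$ on the channels adjacent to $\mathcal V_0$, and $f_0=\mathbf 1_{\rho_0>1/2}$ elsewhere. Any flip that changes $f_0$ takes place in $\{\max_r\rho_r\le0.7\}$. By Lemma 5.2, only flips inside these channels contribute to its energy, up to a negligible error. Hence $\mathcal E_2(f_0)\le C$.

**Lemma 8.1.** *Let $|g|\le1$ and $\mathcal E_2(g)\le C$, and suppose that $\mathcal Lg=o(L^{-3})$ uniformly on the channels. With $g_r=\mu^r(g)$,*
$$\mathcal E_2(f_0,g)=4m_L\sum_{r\ne0}(g_0-g_r)+o(1).$$

*Proof.* Pass to a subsequence along which the $g_r$ converge and the image of $g\mathbf 1_{\mathcal S}\mu_2$ under $W$ converges to some $\hat g(w)\,dw$.

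Let $F$ be smooth, with $F'$ compactly supported in $(0,1)$. Apply Proposition 7.1 to $g$ times a smooth cutoff in $W$ that equals one near the support of $F'$. The contribution of $\mathcal S$ to $\mathcal E_2(F(U_2-U_1),g)$ is then
$$-2m_L\int_0^1F''\hat g+o(1).\tag{8.1}$$
If $F$ itself has compact support, this contribution equals $-L^3\mu_2(\mathbf 1_{\mathcal S}F\,\mathcal Lg)=o(1)$. So $\hat g$ is affine. By Proposition 7.3, applied at both ends of the channel, its end values are the limits of $g_0$ and $g_1$.

For $F=F_0$, (8.1) is therefore $2m_L(g_0-g_1)+o(1)$. Sum over the two channels leading to each $\mathcal V_r$. ∎

**The first tunneling time.** Fix $\alpha>0$. Let $g(\sigma)=\mathbb E_\sigma e^{-\alpha T/\theta_L}$, where $T$ is the hitting time of $\mathcal V'=\bigcup_{r\ne0}\mathcal V_r$. Outside $\mathcal V'$ we have $\mathcal Lg=\alpha g/\theta_L$. Thus $\mathcal E(g)=\mu((1-g)\mathcal Lg)\le\alpha/\theta_L$, and Lemma 8.1 applies. On the other hand,
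$$\mathcal E_2(f_0,g)=-4qm_L\theta_L\,\mu(f_0\mathcal Lg)=-4m_L\alpha g_0+o(1).$$
Comparing the two expressions gives $g_0\to(q-1)/(q-1+\alpha)$. Hence
$$T_1/\theta_L\ \text{ converges in law to an exponential variable of rate }q-1.\tag{8.2}$$

**The stationary flux of paths.** In the stationary process, let $\mathcal Q$ be the intensity per unit time of the transition paths from $\mathcal V_0$ to $\mathcal V'$, viewed as a measure on paths. Its total mass is the capacity $\mathcal E(h)$, where $h(\sigma)$ is the probability of reaching $\mathcal V_0$ before $\mathcal V'$.

The function $h$ is harmonic outside the valleys and agrees with $f_0$ on them. So $\mathcal E(h)=\mathcal E(f_0,h)\le\mathcal E(f_0)$. By Lemma 8.1,
$$\hat{\mathcal Q}:=q\theta_L\mathcal Q\quad\text{has total mass }q-1+o(1).\tag{8.3}$$

Let $\hat{\mathcal Q}_{\mathcal S}$ be its restriction to the paths that run in $\mathcal S$ and end in $\mathcal V_1$. Under the stationary process, let $\omega$ be the sojourn in $\mathcal S$ that contains time zero, and let $|\omega|$ be its duration. Stationarity gives
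$$\int\Phi\,d\hat{\mathcal Q}_{\mathcal S}=\int_{\mathcal S}\mu_2(d\sigma)\;\mathbb E\Big[\frac{t_L}{|\omega|}\Phi(\omega);\ \omega\text{ goes from }\mathcal V_0\text{ to }\mathcal V_1\ \Big|\ X_0=\sigma\Big].\tag{8.4}$$
Given $X_0$, the past and the future are independent copies of the process. Also, $\mathbf Y$ is asymptotically uniform under $\mu_2$ on $\mathcal S$. Let $\Phi\ge0$ be a bounded continuous function of the rescaled path. By Proposition 7.2 and Fatou's lemma, the lower limit of (8.4) is at least the same expression for Brownian motion.

The Brownian expression is the intensity measure of the crossings from $0$ to $1$ of a stationary standard Brownian motion reflected in $[0,1]$, together with an independent centre. A round trip has mean duration $2$, so this measure has mass $1/2$. By Williams' decomposition [23], the path from the last zero to the hitting time of $1$ is a three-dimensional Bessel process. The measure is thus one half of the law in Theorem 4.1.

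There are $2(q-1)$ channels adjacent to $\mathcal V_0$, so these lower bounds exhaust the mass in (8.3). Consequently:

(∗) *Paths that do not run in a single channel have $\hat{\mathcal Q}$-mass $o(1)$. In each channel, the rescaled image of $\hat{\mathcal Q}$ converges to one half of the law in Theorem 4.1.*

*Proof of Theorems 4.1 and 4.2.* Divide time into windows of length $\varepsilon\theta_L$, separated by gaps of length $\sqrt{\theta_L}$.

Consider one window started from $\mu^0$. By (8.2), it contains a transition with probability $(q-1)\varepsilon+O(\varepsilon^2)+o(1)$. By stationarity, spin symmetry and (8.3), the expected number of transitions in it is at most $(q-1)\varepsilon+o(1)$. So two or more transitions occur with probability $O(\varepsilon^2)+o(1)$.

The law of the first path, restricted to the event that it is completed in the window, is dominated by $\varepsilon\theta_L\mathcal Q/\mu(\mathcal V_0)=(1+o(1))\varepsilon\hat{\mathcal Q}$. Comparing masses shows that it is within $O(\varepsilon^2)+o(1)$ of $\varepsilon\hat{\mathcal Q}$ in total variation.

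With probability $1-o(1)$, the process is in a valley at both ends of a given gap and makes no transition during it. Let $A$ be an event determined before the gap. The law of the configuration at the end of the gap, restricted to $A$, has a bounded $\mu$-density $\varphi$ with $\mathcal E(\varphi)\le C\theta_L^{-1/2}$. By (6.2), applied to each constant $\sigma^*$, this law is within $o(1)$ of a linear combination of the $\mu^r$. Up to an error $o(1)$, each window therefore starts afresh in the current valley.

Over a time $K\theta_L$, the accumulated error is $O(K\varepsilon)+o(1)$. Let $L\to\infty$, then $\varepsilon\to0$, then $K\to\infty$. The rescaled transition times converge to a Poisson process of rate $q-1$. Up to symmetry, the paths are asymptotically independent of each other and of these times. Each has law within $o(1)$ of $\hat{\mathcal Q}/(q-1)$ in total variation. Now apply (∗). ∎

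Corollary 4.1 is the case $q=2$.

*Proof of Theorem 3.1.* Part (a) follows from (∗) and the preceding proof, since a flip changes $W$ by $o(1/L)$. Part (b) follows from Proposition 7.2, since a Brownian motion started at $w$ reaches $1$ before $0$ with probability $w$.

For (c), consider the configuration at a uniform time under $\hat{\mathcal Q}_{\mathcal S}$. Its $\mu_2$-density is the conditional expectation in (8.4) with $\Phi=1$. By Proposition 7.2, this density is asymptotically bounded below, in probability, by its Brownian counterpart, which depends only on $W$. The two have the same limiting mass, so their difference tends to zero in $L^1$.

By Lemmas 5.1 and 5.2(a), the two shapes are thus asymptotically independent, each with law $\nu$. Under $\nu$, the cut edges form a random walk bridge with exponential moments and variance $\chi$ per column, and the contour stays within $O(R)$ of them. The invariance principle for random walk bridges completes the proof. ∎

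## A. Appendix

### A.1 Proof of Lemma 6.4

We fix the root, and average over it at the end. A move of animals corresponds to at most $n$ moves of rooted sequences, whose weights are smaller by a factor of order $n$. Hence the rooted version of $\mathcal D$, restricted to $n\ge L/3$, has average at most $C\mathcal D$. We keep the notation $\nu,\mathcal D$ for the rooted objects.

**Step 1: the order of the pieces.** Given the counts $N=(N_P)$, the order of the pieces is uniform. Adjacent transpositions, each at rate one, have spectral gap $2-2\cos(\pi/n)$ [1]. Therefore
$$\mathbb E\operatorname{Var}(F\mid N)\le L^{2+\delta}\mathcal D(F)+o(1).$$
It remains to bound the variance of $F(N):=\mathbb E[F\mid N]$.

**Step 2: removing one piece.** Call a piece *special* if it is neither $I_0$ nor $I_1$. Since the total displacement is fixed, the counts of the special pieces determine $N$. Let $N^{-P}$ have one fewer $P$, with the counts of $I_0$ and $I_1$ adjusted.

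Call $N$ *admissible* if $n\ge L/2$, all pieces have size at most $R+2$, and $N_{I_i}/(np(I_i))\in[2/3,3/2]$ for $i=0,1$. We claim that for each special $P$,
$$\sum_{N\text{ admissible}}\nu(N)N_P\,|F(N)-F(N^{-P})|^2\le L^{2+\delta}\mathcal D(F).\tag{A.1}$$

Give every sequence with one marked occurrence of $P$ the $\nu$-mass of the sequence. We use two operations on a marked string, both performed by exchanges.

- To *export* its last piece, carry that piece to a uniformly chosen slot and unmark it. The rest of the marked string counts as a single object.
- To *import* $I_i$, choose an unmarked $I_i$ uniformly and carry it to the end of the marked string.

Let $P$ have displacement $(\ell,j)$. Replace $P$ by $I_jI_0^{\ell-1}$ and export these copies of $I_0$. Then repeat the following while the marked piece is $I_i$ with $i\ne0$.

- If $i>0$, import $I_0$, replace $I_iI_0$ by $I_{i-1}I_1$, and export $I_1$.
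- If $i<0$, import $I_1$, replace $I_iI_1$ by $I_{i+1}I_0$, and export $I_0$.

After every operation, the arrangement of the unmarked pieces and the marked string is uniform. So the final sequence is uniform with counts $N^{-P}$. The path uses at most $CRL$ moves.

Counting arrangements shows that exporting $I_i$ multiplies the mass of an arrangement by at most $2p(I_i)$. Importing $I_i$ multiplies it by at most $2/p(I_i)$. There are at most $2|P|$ such operations. Hence a marked sequence always has mass at most
$$C4^{|P|}\frac{p(P)}{p(\text{marked string})}\,\nu(\text{sequence}).$$
By (5.4), $p(\text{marked string})\ge c2^{-|P|}p(P)$, so this is at most $L^\delta\nu(\text{sequence})$. The same bound holds while a piece travels, because the current state determines the arrangement before the export or after the import.

Given a move, there are $O(RL)$ choices for the stage and the marks. So each move carries at most $L^{1+\delta}$ times its coefficient in $\mathcal D$. Cauchy–Schwarz gives (A.1).

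**Step 3: the counts.** Let $N,N'$ be independent with law $\nu$, and put $K=\sqrt{\log\log L}$. With probability $1-o(1)$, both satisfy (R4), contain only pieces of size at most $R+2$, and obey
$$(N_P-N'_P)^2\le L^\delta(1+N_P\wedge N'_P)\ \text{ for all }P,\qquad\sum_P|P|\,|N_P-N'_P|\le K\sqrt L.\tag{A.2}$$
The first bound follows from (R4). For the second, the local limit theorem shows that $(n-L/\bar\ell)/\sqrt L$ is tight. Given $n$ in such a range, each half of the sequence has bounded density with respect to independent pieces. For $m\le L$ independent pieces, (5.4) gives
$$\mathbb E\sum_P|P|\,|N_P-mp(P)|\le\sqrt L\sum_P|P|\sqrt{p(P)}\le C\sqrt L,$$
and Markov's inequality gives the second bound.

For such a pair, pass from $N$ to $N'$ by adjusting the special types in a fixed order, one unit at a time. Every count vector $J$ on this path is admissible. Following the encoding method of [11], put $J'=N+N'-J$. We have
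$$\nu(N)\propto(n-1)!\prod_P\frac{p(P)^{N_P}}{N_P!}.$$
In the ratio $\nu(N)\nu(N')/(\nu(J)\nu(J'))$, the powers of $p$ cancel. For special $P$, we have $J_P!\,J'_P!\le N_P!\,N'_P!$. The three remaining factorials have arguments of order $L$ that differ by $O(K\sqrt L)$, with equal sums in the numerator and the denominator. Since the second derivative of $\log x!$ is $O(1/x)$, the ratio is at most $e^{CK^2}\le L^\delta$.

Consider a step between $J$ and $J^{-P}$. The pair $(N,N')$ is determined by $J$, $P$, $J'$ and $N_P$. By (A.2), the number of possible values of $N_P$ and the number of steps of type $P$ are both at most $\sqrt{L^\delta J_P}$. There are at most $L^\delta$ types. Apply Cauchy–Schwarz over the types and over the steps of each type, and sum over $J'$. This gives
$$\operatorname{Var}F(N)\le L^\delta\sum_P\sum_{J\text{ admissible}}\nu(J)J_P\,|F(J)-F(J^{-P})|^2+o(1).$$
Now apply (A.1). ∎

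### A.2 Proof of Lemma 7.1

We first bound $|K_3|$. Read both animals from a fixed column $x$. At a polynomial cost in probability, we may take their pieces to be independent. Pieces larger than $\log^2L$ have superpolynomially small probability and can be discarded.

Whenever $\mathsf d(y)\le\mathsf d(x)+3\log^3L$, the central limit theorem shows that $\mathsf d$ is below $\mathsf d(x)$ after $\lceil\log^8L\rceil$ further columns, with conditional probability at least $1/3$. If $x$ minimizes $\mathsf d$ and $|K_3|>\log^{12}L$, then at least $c\log^4L$ successive trials of this kind fail. Summing over $x$, the probability that $|K_3|>\log^{12}L$ is superpolynomially small.

Call a piece *big* if its size exceeds $(\log\log L)^2$. By (5.4) and a Chernoff bound, an animal has at most $2Le^{-(\log\log L)^2}$ big pieces, except with superpolynomially small probability.

Let $E$ be the event that both animals are regular and a big piece of the first one meets $K_2$. On $E$, carry this piece to the right past $j$ other pieces, for any $1\le j\le L/2$. This preserves $\nu$, and by (R1) it changes $h_1$ by $O(R)$ everywhere. So the column in which the piece originally began belongs to $K_3$ for the new pair. The new pair, the carried piece and that column determine the old pair and $j$. Therefore
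$$\lfloor L/2\rfloor\,\mathbb P(E)\le\mathbb E\big[\#\{\text{big pieces}\}\cdot|K_3|\big]\le2Le^{-(\log\log L)^2}\log^{12}L+o(1)=o(L).$$
The same argument applies to the second animal. ∎
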